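\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Mg}{\overline{\mathcal M}_{g}}
\newcommand{\Mp}{\overline{\mathcal M}_{g,1}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ev}{\operatorname{ev}}

\title{Schiffer Variations and Moving Curves on the Moduli Space of Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $g\geq 2$, the moduli space of stable genus $g$ curves is swept out by curves on which its tangent bundle has a subbundle of positive degree. Moreover, every symmetric differential on it vanishes on all Schiffer variations. Both facts follow from a bound for the vanishing orders of a section of $\psi^{d}$ at all boundary strata of $\Mp$ in terms of lengths on a single ribbon graph.
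\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{C}, Chen studies the curves $W_{d,g}(E)$ that parameterize simply branched covers of an elliptic curve $E$ with one moving branch point. Together they are Zariski dense in $\Mg$. His purpose is to test divisor classes against them, and so to bound from below the infimum $s_g$ of the slopes of effective divisors. The order of magnitude of $s_g$ has since been found by Bakker and Grushevsky \cite{BG}.

\begin{proposition}\label{bg}
There are absolute constants $0<c<C$ such that $c/(\log g)^2\leq s_g\leq C/(\log g)^2$.
\end{proposition}

Let $\Omega$ be the cotangent bundle of the stack $\Mg$. Its determinant $13\lambda-2\delta$ is big for $g\geq 22$ and for $g=19,20$, cf. \cite{HM}, \cite{EH}, \cite{FJP} and \cite{F1}. By Proposition \ref{bg}, for large $g$ the boundary term makes up a negligible part of the degree of $\Omega$ on any moving curve. One may therefore expect $\Omega$ to behave on such curves like the logarithmic cotangent bundle, for which the following is known \cite{EV}.

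\begin{proposition}
For a non-isotrivial family of stable curves over a complete curve $B$ with smooth general fiber, the pullback of $\Omega(\log\delta)$ to $B$ is ample.
\end{proposition}

A theorem of Campana and P\u aun \cite{CP} points in the same direction.

\begin{proposition}
If $Y$ is a smooth projective variety that is not uniruled, every torsion-free quotient of $\Omega_Y$ has nonnegative degree on all moving curves.
\end{proposition}

That theorem concerns quotients defined on all of $Y$, and a given curve may carry many others.

\begin{question}\label{q}
For large $g$, is $\Omega$ nef on every curve through a very general point of $\Mg$?
\end{question}

A positive answer would be a vector bundle form of the Harris--Mumford theorem. We show that the answer is negative in every genus.

\begin{theorem}\label{moving}
For every $g\geq 2$ there is a family of nonconstant maps $B\to\Mg$ from smooth projective curves, dominating $\Mg$, such that the pullback to $B$ of the tangent bundle of $\Mg$ has a line subbundle of positive degree.
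\end{theorem}

The tangent directions responsible for this are classical.

\begin{definition}
Let $p$ be a point of a smooth curve $X$. A \emph{Schiffer variation} at $p$ is a generator $\xi$ of the kernel of $H^1(T_X)\to H^1(T_X(p))$. Under Serre duality it is evaluation of quadratic differentials at $p$.
\end{definition}

\begin{theorem}\label{vanishing}
For every line bundle $A$ on $\Mg$ there is a constant $C_A$ with the following property. If $j\geq 0$ and $m>C_Aj$, then every $\sigma\in H^0(\Mg,\Sym^m\Omega\otimes A^{j})$ vanishes on all Schiffer variations. In particular, this holds for every symmetric differential of positive degree.
\end{theorem}

The curves $W_{d,g}(E)$ are everywhere tangent to Schiffer variations. Hence they form a Zariski dense collection of curves on which all symmetric differentials of $\Mg$ vanish. Similar behavior is known on Hilbert modular varieties, where it comes from a foliation \cite{DR}. Here the Schiffer variations span the whole tangent space, and the cause lies at the boundary.

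To describe it, we pass to $\Mp$ with its cotangent line bundle $\psi$. By a \emph{ribbon graph} for a pointed surface $(X,p)$ we mean a metric graph $\Gamma\subset X$ with all valences at least three and total length $1/2$, whose complement is an open disc containing $p$. The boundary of the disc thus has length one. A \emph{multicurve} is a collection of disjoint simple closed curves in $X\setminus p$ that are essential, non-peripheral and pairwise non-isotopic. Each curve $\gamma$ in it is freely homotopic to a unique cyclically reduced edge path, whose length we denote by $\ell_\Gamma(\gamma)$.

\begin{theorem}\label{graph}
Let $s$ be a nonzero section of $\psi^d$ on $\Mp$ that vanishes on the boundary. Then there is a ribbon graph $\Gamma$ with the following property. For every multicurve $\gamma_1,\ldots,\gamma_k$ and all positive integers $a_1,\ldots,a_k$, there is a holomorphic map $\phi$ from the unit disc to $\Mp$ such that

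(1) $\phi(q)$ is smooth for $q\neq 0$, and $\phi(0)$ has the topological type obtained by pinching the $\gamma_i$;

(2) the node corresponding to $\gamma_i$ has local equation $uv=q^{a_i}$;

(3) $\ord_0\phi^*s\leq d\sum_i a_i\,\ell_\Gamma(\gamma_i)^2$.
\end{theorem}

The graph depends only on $s$, and the bound involves no unspecified constant. The second point is essential, since Theorem \ref{moving} will follow with a margin of order $1/g^2$.

The idea of bounding the vanishing order of a modular form by starting from the maximum of its norm is classical for Siegel modular forms, cf. \cite{PY}. The closest earlier work is the lower bound in \cite{BG}, which uses a plumbing disc for one node. We combine plumbing with Strebel's extremal problem \cite{S}, whose relation to $\psi$ goes back to Kontsevich \cite{K}. Cutting ribbon graphs along multicurves is studied in \cite{A+}, and slicing a vertex at three corners appears in \cite{Ch}.

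Our results do not settle the main open problems on the birational geometry of $\Mg$. They do not determine its Kodaira dimension for $g=17,18$, or the largest dimension of a uniruled subvariety, for which see \cite{F2}. They show that nefness of $\Omega$ on moving curves cannot be used to attack such problems.

In section 2 we prove Theorem \ref{graph} and deduce Theorems \ref{moving} and \ref{vanishing}. Section 3 contains applications. We work over $\mathbb C$ with $g\geq2$, and moduli spaces are stacks unless stated otherwise. We use freely that $\psi$ is big on $\Mp$, since it is nef and $\psi^{3g-2}=1/(24^gg!)$.

\section{The geometry of Schiffer variations}

\subsection{The extremal disc}\

Fix $s$ as in Theorem \ref{graph}. For a smooth pointed curve $(X,p)$ put
$$\|s\|(X,p)=\sup_f\big|s\big(f'(0)^{\otimes d}\big)\big|,$$
where $f$ runs over the injective holomorphic maps from the unit disc to $X$ with $f(0)=p$.

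We recall Strebel's theorem \cite[\S\S 23--24]{S}. The supremum is attained by a disc that depends continuously on $(X,p)$. If $z=e^{2\pi iw}$ is its coordinate, then $dw^2$ extends to a holomorphic quadratic differential on $X\setminus p$. The complement of the disc is the graph of critical horizontal trajectories, and it is a ribbon graph in our sense.

By the Schwarz lemma, $\|s\|$ is at most a constant times the norm of $s$ in the hyperbolic metric of the compact curve $X$. This metric on $\psi$ has at most logarithmic growth along the boundary of $\Mp$, cf. \cite{W}. Since $s$ vanishes on the boundary, $\|s\|$ tends to zero there. Hence it attains a maximum $M>0$.

From now on $(X,p)$ is a point where the maximum is attained, and $\Gamma$ is its ribbon graph. Write $w=x+iy$. The punctured extremal disc is the flat cylinder
$$P=(\mathbb R/\mathbb Z)\times(0,\infty).$$
Its boundary circle is divided by \emph{corners}, which map to vertices of $\Gamma$, into \emph{sides}. Two sides map to each edge.

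Let $\nu$ be a Beltrami coefficient on $X$ with $\|\nu\|_\infty<1$ that vanishes for $y\geq1$. We regard it as a function on $P$ using the coordinate $w$. It defines a pointed curve $X_\nu$ on which $z$ is still a holomorphic coordinate near $p$. So we may write $s(X_\nu)=S(\nu)\,(dz)^d$, and $|S(0)|=M$.

\begin{lemma}\label{dirichlet}
We have $\log|S(\nu)|\leq\log M+2\pi d\,\mathcal E(\nu)$, where
$$\mathcal E(\nu)=\int_P\Big(\frac{|1+\nu|^2}{1-|\nu|^2}-1\Big)\,dx\,dy.$$
\end{lemma}

\begin{proof}
With its new complex structure, $P\cup p$ is an embedded disc in $X_\nu$. Let $\rho$ be its conformal radius at $p$ with respect to $z$. The maximality of $M$ gives $|S(\nu)|\rho^d\leq M$.

As $Y\to\infty$, the annulus $0<y<Y$ has modulus $Y+\frac{1}{2\pi}\log\rho+o(1)$ in the new structure. For $Y>1$, the function $y/Y$ has Dirichlet integral $(Y+\mathcal E(\nu))/Y^2$ on it. By the Dirichlet principle the modulus is at least
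$$\frac{Y^2}{Y+\mathcal E(\nu)}\geq Y-\mathcal E(\nu).$$
Thus $\log\rho\geq-2\pi\mathcal E(\nu)$, and the lemma follows.
\end{proof}

\subsection{Degeneration}\

Fix a multicurve $\gamma_1,\ldots,\gamma_k$ with weights $a_i$. Put
$$\ell_i=\ell_\Gamma(\gamma_i),\qquad \tau=\sum_i a_i\ell_i^2.$$
Thicken $\Gamma$ to a surface with a disc for each vertex and a band for each edge. Isotope the multicurve into this surface so that it crosses the bands as few times as possible. Then each $\gamma_i$ follows its reduced edge path. Let $n_i(e)$ be the number of times it runs through the band of an edge $e$.

Cut the thickened graph along the multicurve. Collapse each piece of a vertex disc to a point, and each piece of a band to a segment having the length of the original edge. The result is a possibly disconnected metric graph with a cyclic ordering at each vertex. It has one boundary cycle of length one, and two of length $\ell_i$ for each $i$.

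Attach $P$ to the first cycle and a half-infinite flat cylinder to each of the others, and fill in the punctures. The two cylinders belonging to $\gamma_i$ become unit discs with coordinates $u_i$ and $v_i$. Normalize these so that $u_iv_i=1$ for boundary points that came from the same point of $\gamma_i$. Identifying the two centers for each $i$ gives a stable pointed curve $\phi(0)$ of the required topological type.

For $|q|<1$, let $\phi(q)$ be obtained from $\phi(0)$ by the plumbing $u_iv_i=q^{a_i}$. This is a holomorphic family satisfying (1) and (2) of Theorem \ref{graph}. Every fiber contains the unit disc $P\cup p$ with its coordinate $z$. Hence $\phi^*s=G(q)\,(dz)^d$, where $G$ is holomorphic and $|G|\leq M$. If $G$ vanishes to order at least $n$ at the origin, the Schwarz lemma gives
\begin{equation}\label{schwarz}
|G(q)|\leq M|q|^n.
\end{equation}

We will bound $|G(q)|$ from below for $q=e^{-2\pi h}$ with $h>0$ small. For such $q$, the curve $\phi(q)$ arises from $X$ by inserting along each $\gamma_i$, without twist, a flat cylinder of circumference $\ell_i$ and height $a_i\ell_ih$. The two sides of $P$ lying over an edge $e$ are now separated by a flat rectangle of height $b_eh$, where $b_e=\sum_i a_i\ell_in_i(e)$. Note that
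\begin{equation}\label{sum}
\sum_e b_e\cdot\mathrm{length}(e)=\tau.
\end{equation}

\begin{lemma}\label{qc}
For small $h>0$ there is a quasiconformal homeomorphism $F_h:X\to\phi(e^{-2\pi h})$, equal to the identity for $y\geq1$, whose Beltrami coefficient $\mu_h$ satisfies
$$\|\mu_h\|_\infty\leq k_0<1,\qquad \int_P\mu_h\,dx\,dy=-\frac{\tau h}{2}+o(h),\qquad\int_P|\mu_h|^2\,dx\,dy=o(h).$$
Here $k_0$ is independent of $h$. Moreover, $\mu_h\to0$ almost everywhere.
\end{lemma}

\begin{proof}
Choose a smooth function $\beta\geq0$ on the closure of $P$ minus the corners with three properties. It vanishes for $y\geq1$. It equals $b_e/2$ in a neighborhood of the interior of each side over $e$. Near each corner $c$, it depends only on $\arg(w-c)$.

Then $\beta$ is bounded and $|\nabla\beta|\leq C/r$, where $r$ is the distance to the nearest corner. So $\nabla\beta$ is integrable, and by \eqref{sum},
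$$\int_P\beta_x\,dx\,dy=0,\qquad\int_P\beta_y\,dx\,dy=-\tau.$$

Fix a large number $R$, and on the region $r\geq Rh$ put
$$F_h(w)=w-ih\beta(w).$$
For $R$ large and $h$ small, we have $h|\nabla\beta|\leq1/2$ on this region, and $\beta$ is locally constant on the part of it where $y\leq h\sup\beta$. Thus $F_h$ preserves vertical lines and is increasing on each of them. It carries each side over $e$ to the middle line of the rectangle inserted along $e$. It therefore defines an embedding into $\phi(e^{-2\pi h})$ of the complement in $X$ of the flat discs of radius $Rh$ about the vertices. There we have
\begin{equation}\label{mu}
|\mu_h|\leq\frac13,\qquad \mu_h=\frac h2(\beta_y-i\beta_x)+O\Big(\frac{h^2}{r^2}\Big).
\end{equation}

Since $X$ and $\phi(e^{-2\pi h})$ have the same genus, the complement of the image consists of one topological disc for each vertex. On its boundary, $F_h$ is a diffeomorphism between smooth curves that avoid the cone points. Hence $F_h$ extends quasiconformally over the disc.

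After rescaling the flat metrics by $1/h$, the source disc, the target disc and the boundary map are all independent of $h$, because $\beta$ is homogeneous of degree zero near the corners. We use one fixed extension in the rescaled picture. Its dilatation is then independent of $h$, which gives $k_0$.

The discs have flat area $O(h^2)$, and the integral of $h|\nabla\beta|$ over them is also $O(h^2)$. The integral of $h^2/r^2$ over the region $r\geq Rh$, $y\leq1$ is $O(h^2\log(1/h))$. The remaining assertions now follow from \eqref{mu}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{graph}]
It remains to prove (3). Fix $R_0>1$ with $R_0k_0<1$. By \cite{AB}, $S(\zeta\mu_h)$ is holomorphic in $\zeta$ for $|\zeta|\leq R_0$. The coefficients $\zeta\mu_h$ are bounded by $R_0k_0$ and tend to zero almost everywhere. Hence $X_{\zeta\mu_h}$ tends to $(X,p)$ uniformly in $\zeta$, again by \cite{AB}. In particular $S(\zeta\mu_h)\neq0$ for small $h$, and
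$$U_h(\zeta)=\log|S(\zeta\mu_h)|-\log M+2\pi d\tau h\operatorname{Re}\zeta$$
is a harmonic function with $U_h(0)=0$.

By Lemma \ref{qc},
$$\mathcal E(\zeta\mu_h)=2\operatorname{Re}\int_P\zeta\mu_h+O\Big(\int_P|\mu_h|^2\Big)=-\tau h\operatorname{Re}\zeta+o(h)$$
uniformly for $|\zeta|\leq R_0$. So Lemma \ref{dirichlet} gives $U_h\leq\eta_h$ for some constant $\eta_h=o(h)$. Harnack's inequality for the nonnegative harmonic function $\eta_h-U_h$ yields
$$\eta_h-U_h(1)\leq\frac{R_0+1}{R_0-1}\,\eta_h.$$
Since $S(\mu_h)=G(e^{-2\pi h})$, we obtain
$$\log|G(e^{-2\pi h})|\geq\log M-2\pi d\tau h-o(h).$$
Comparing with \eqref{schwarz} and letting $h\to0$, we get $n\leq d\tau$.
\end{proof}

\subsection{Short multicurves}\

\begin{definition}
Let $\Sigma\subset\Mp$ be the set of stable pointed curves such that the normalization of the component containing the marked point is rational and has exactly two or three points lying over nodes. Put $\epsilon=1/(4800g^2)$.
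\end{definition}

\begin{proposition}\label{short}
On every ribbon graph $\Gamma$ of genus $g$ there is a multicurve with positive integer weights $a_i$, whose pinching has the topological type of a point of $\Sigma$, such that
$$\sum_i a_i\,\ell_\Gamma(\gamma_i)^2\leq\frac12-\epsilon.$$
\end{proposition}

\begin{proof}
Identify the boundary $\mathbb R/\mathbb Z$ of the face with the unit circle in the plane, oriented counterclockwise. We continue to normalize lengths of arcs so that the whole circle has length one.

\emph{Step 1: cells.} An edge has two sides $[a,b]$ and $[c,d]$, glued so that $a$ is identified with $d$ and $b$ with $c$. Its \emph{strip} is the region bounded by these two arcs and the parallel chords $bc$ and $da$.

Let $\theta$ be the permutation of the corners that sends the end of each side to the beginning of its partner. Thus $\theta(b)=c$ and $\theta(d)=a$. The cycles of $\theta$ list the corners at each vertex in cyclic order.

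The oriented boundaries of the strips add up to the circle plus all the chords $c\to\theta(c)$. Equivalently, the circle is the sum of the boundaries of the strips and of the closed polygons
$$c\to\theta^{-1}(c)\to\theta^{-2}(c)\to\cdots,$$
one for each vertex. Write each polygon as a sum of oriented triangles by drawing the diagonals from one of its corners. Taking winding numbers, we see that almost every point of the unit disc lies in a strip or in a counterclockwise triangle. Call these regions \emph{cells}. There are at most $6g-3$ strips and $4g-2$ triangles, so there are fewer than $10g$ cells.

\emph{Step 2: the multicurve of a cell.} The two or three chords bounding a cell cut off arcs of the circle on the side away from the cell. Call them the \emph{outer arcs}, and denote their lengths by $t_j$. Each outer arc maps to a closed edge path in $\Gamma$.

For a strip, take a neighborhood of $p$ together with an arc from $p$ to $p$ that crosses the edge once. This is a sphere with two holes containing $p$. Its boundary curves are homotopic to the two outer arcs.

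For a triangle with corners $c_1,c_2,c_3$ in counterclockwise order, join $p$ to the vertex by three arcs through these corners, and take a neighborhood of their union. Follow the boundary of this neighborhood along the outer arc from $c_1$ to $c_2$. It then turns around the vertex through $\theta(c_2),\theta^2(c_2),\ldots$ until it reaches one of the three chosen corners. That corner is $c_1$, because $c_1,c_2,c_3$ are in cyclic order for $\theta^{-1}$. So each outer arc closes up separately, and the neighborhood is a sphere with three holes.

As $\Gamma$ has no vertex of valence one, an outer arc is a nonempty edge path without backtracking. It is therefore nontrivial in $\pi_1(\Gamma)=\pi_1(X\setminus p)$. Its cyclically reduced length is at most $t_j<1$, so it is not peripheral. Give each boundary curve weight one. If two of them are isotopic, they bound an annulus outside the neighborhood, and we replace them by a single curve of weight two. Pinching the resulting multicurve gives a point of $\Sigma$, and
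$$\sum_i a_i\ell_\Gamma(\gamma_i)^2\leq\sum_j t_j^2.$$

\emph{Step 3: choice of the cell.} Put $r=1/(40g)$. Some cell meets the Euclidean disc of radius $r$ about the origin in area at least $\pi r^2/(10g)$. Its width is then at least $\pi r/(20g)=2\pi r^2$.

The width of a strip is at most $2\pi$ times the length of its edge. The width of a triangle is at most $2\pi\min t_j$. Hence $t_1+t_2\leq1-r^2$ for a strip, and all $t_j\geq r^2$ for a triangle.

If some $t_j>1/2$, the corresponding chord separates the cell from the origin and lies at distance $\sin\pi(t_j-1/2)$ from the origin. This distance is at most $r$. So in all cases $t_j\leq T=(1+r)/2$.

The convex function $\sum t_j^2$ takes its maximum at a vertex of the polygon cut out by these constraints, where $t_1+t_2+t_3=1$ for a triangle. In both cases we get
$$\sum_j t_j^2\leq T^2+(1-T-r^2)^2+r^4=\frac12-\frac{r^2}{2}+r^3+2r^4\leq\frac12-\frac{r^2}{3}=\frac12-\epsilon.\qedhere$$
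\end{proof}

We say that a section has \emph{order at least $m$ on $\Sigma$} if $\ord_0\phi^*s\geq m$ for every holomorphic disc $\phi$ with $\phi(0)\in\Sigma$ and smooth general fiber.

\begin{corollary}\label{half}
If a nonzero section $s$ of $\psi^d$ has order at least $m$ on $\Sigma$, then $m\leq(\frac12-\epsilon)d$.
\end{corollary}

\begin{proof}
Since $\psi$ is big, some power $\psi^N$ has a nonzero section $s_0$ vanishing on the boundary. Apply Theorem \ref{graph} and Proposition \ref{short} to $s^ns_0$. We get $nm\leq(\frac12-\epsilon)(nd+N)$. Now let $n\to\infty$.
\end{proof}

\subsection{The cotangent bundle}\

Let $\pi:\Mp\to\Mg$ be the universal curve, so that $\psi=\omega_\pi$. We have $\Omega=\pi_*(\Omega_\pi\otimes\omega_\pi)$, cf. \cite{HM}. The natural map $\Omega_\pi\to\omega_\pi$ gives an evaluation map
$$\ev:\pi^*\Omega\to\psi^2.$$
It is surjective at every smooth pointed curve $(X,p)$, and the image of its transpose is the line of Schiffer variations at $p$.

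\begin{lemma}\label{ev}
The map $\ev$ vanishes at every point of $\Sigma$.
\end{lemma}

\begin{proof}
Suppose the normalization of the marked component has two points over nodes. Then the corresponding point of the universal curve is a node $uv=t$ of a fiber. There $\omega_\pi$ is generated by $du/u$. The generators $du$ and $dv$ of $\Omega_\pi$ map to $u$ and $-v$ times this generator, so both images vanish at the node.

Suppose it has three points over nodes. Then $p$ is a smooth point of a stable curve $X$. A section of $\Omega_X\otimes\omega_X$ pulls back to a quadratic differential on $\mathbb P^1$ with at most three poles, all simple. Such a differential is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanishing}]
As $\psi$ is big, there are $n,N>0$ and a nonzero section $s_A$ of $\psi^N\otimes\pi^*A^{-n}$. Suppose $\sigma$ does not vanish on all Schiffer variations. Then $\ev(\sigma)$ is a nonzero section of $\psi^{2m}\otimes\pi^*A^j$. By Lemma \ref{ev} it has order at least $m$ on $\Sigma$. Corollary \ref{half}, applied to $\ev(\sigma)^ns_A^j$, gives
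$$nm\leq\Big(\frac12-\epsilon\Big)(2nm+Nj).$$
Hence $m\leq Nj/(4n\epsilon)$, and we may take $C_A=N/(4n\epsilon)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{moving}]
Write the image of $\ev$ as $\mathcal I\otimes\psi^2$. Let $\mathcal Y$ be the normalized blow-up of the ideal $\mathcal I$, with exceptional divisor $D$. The line bundle $Q=\psi^2(-D)$ on $\mathcal Y$ is a quotient of the pullback of $\Omega$.

We claim that $Q$ is not pseudoeffective. Otherwise $Q+\epsilon\psi$ is big, so $m(Q+\epsilon\psi)$ has a nonzero section for some sufficiently divisible $m$. This is a section of $\psi^{(2+\epsilon)m}$ on $\Mp$. A disc with smooth general fiber lifts to $\mathcal Y$. If it is centered on $\Sigma$, then by Lemma \ref{ev} its lift is centered on $D$. So the section has order at least $m$ on $\Sigma$. This contradicts Corollary \ref{half}, because $(\frac12-\epsilon)(2+\epsilon)<1$.

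Choose a smooth projective variety $Y$ with a surjective generically finite map to $\mathcal Y$. The pullback of $Q$ to $Y$ is not pseudoeffective either. By \cite{BDPP}, a line bundle that is not pseudoeffective has negative degree on the members of some covering family of curves. Let $B$ be the normalization of a general member. Then $Q^{-1}|_B$ is a subbundle of positive degree in the pullback of the tangent bundle of $\Mg$. In particular that pullback is not trivial, so $B\to\Mg$ is not constant. These curves dominate $\Mg$ because $Y$ does.
\end{proof}

\section{Applications}

\subsection{Simply branched covers}\

\begin{corollary}
Every symmetric differential of positive degree on $\Mg$ pulls back to zero on $W_{d,g}(E)$, for all $d$ and all positions of the fixed branch points. The same holds for simply branched covers of any fixed curve with one moving branch point.
\end{corollary}

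\begin{proof}
Near the ramification point $p$ over the moving branch point, the cover has the form $z\mapsto z^2+t$. Away from $p$, the covering map trivializes the family to first order. The Kodaira--Spencer class is therefore represented by a multiple of the principal part $z^{-1}\partial_z$ at $p$. This is a Schiffer variation, and Theorem \ref{vanishing} applies.
\end{proof}

\subsection{Birational models}\

Recall that a vector bundle $V$ on a projective variety is \emph{weakly positive} if, for an ample line bundle $A$ and every $a>0$, the bundle $\Sym^{aj}V\otimes A^j$ is generically generated by global sections for some $j>0$.

\begin{corollary}
No smooth projective variety birational to the coarse moduli space of genus $g$ curves has weakly positive cotangent bundle.
\end{corollary}

\begin{proof}
Let $Y$ be such a variety and $A$ an ample line bundle on it. The rational map from the smooth stack $\Mg$ to $Y$ is generically \'etale, and it is defined outside codimension two. Hence $A$ pulls back to a line bundle $A'$ on $\Mg$. Sections of $\Sym^{aj}\Omega_Y\otimes A^j$ pull back to sections of $\Sym^{aj}\Omega\otimes A'^{\,j}$. For $a>C_{A'}$ they all vanish on Schiffer variations, whatever the value of $j$.
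\end{proof}

\subsection{Obstructed deformations of families}\

When $\Mg$ is not uniruled, the positive directions in Theorem \ref{moving} produce deformations that cannot be integrated.

\begin{corollary}
Let $g\geq22$ and let $X$ be a very general curve of genus $g$. There is a family of stable curves over a smooth projective pointed curve $(B,b)$, with fiber $X$ over $b$, whose deformations with $(B,b)$ and $X$ fixed form a non-reduced scheme of dimension zero.
\end{corollary}

\begin{proof}
Take a curve $B_0$ as in Theorem \ref{moving}, with a point $b_0$ mapping to $X$ and a positive subbundle $L$. For large $n$, the bundle $L^n$ has a nonzero section vanishing at $b_0$. Extract an $n$-th root of it. We obtain a finite cover $(B,b)\to(B_0,b_0)$ on which the pullback of $L$ has a nonzero section vanishing at $b$. This section is a nonzero tangent vector to the deformation space.

If the deformation space had positive dimension, Mori's bend-and-break lemma would give a rational curve through $[X]$ in the coarse moduli space. This is impossible, since that space is of general type.
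\end{proof}

\subsection{Slopes}\

Finally we return to the problem studied in \cite{C}, in a pointed form. Let $b_g$ be the largest $b$ for which $\psi-b\delta_0$ is pseudoeffective on $\Mp$. Intersecting with the nef class $\psi^{3g-3}$ used in \cite{P} gives $b_g\leq1/(12g)$.

\begin{corollary}
There are absolute constants $c,C>0$ such that
$$c\,\Big(\frac{\log g}{g}\Big)^2\leq b_g\leq C\,\Big(\frac{\log g}{g}\Big)^2.$$
\end{corollary}

\begin{proof}
A metric graph of total length $L$ and first Betti number $n\geq2$ has an embedded cycle of length $O(L\log n/n)$, cf. \cite{BS}. In a ribbon graph, such a cycle is a nonseparating curve of length $O(\log g/g)$.

Take a rational number $0<b\leq b_g$. The class $2\psi-b\delta_0$ is big. So for some $n$ there is a nonzero section of $\psi^{2n}$ that vanishes on the whole boundary, and to order at least $nb$ along $\delta_0$. Theorem \ref{graph}, applied to the short cycle with weight one, gives the upper bound.

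The Wronskian is a nonzero section of $\binom{g+1}{2}\psi-\lambda$. Hence $b_g\geq1/\big(\binom{g+1}{2}s_g\big)$, and the lower bound follows from the upper bound in Proposition \ref{bg}.
\end{proof}

The last inequality, together with our upper bound for $b_g$, also recovers the lower bound for $s_g$ due to Bakker and Grushevsky.

We have produced one positive direction on a moving curve, and we do not know how many there can be.

\begin{question}
Let $B$ be a curve through a very general point of $\Mg$. Is the rank of an ample subbundle of the tangent bundle of $\Mg$ restricted to $B$ bounded independently of $g$?
\end{question}

\begin{thebibliography}{BDPP}

\bibitem[AB]{AB} L. Ahlfors and L. Bers, Riemann's mapping theorem for variable metrics, \emph{Ann. of Math.} 72 (1960).

\bibitem[A+]{A+} J. E. Andersen, G. Borot, S. Charbonnier, A. Giacchetto, D. Lewa\'nski and C. Wheeler, On the Kontsevich geometry of the combinatorial Teichm\"uller space, arXiv:2010.11806.

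\bibitem[BG]{BG} B. Bakker and S. Grushevsky, The asymptotic slopes of $\overline{\mathcal M}_g$ and $\overline{\mathcal A}_g$, arXiv:2612.02343.

\bibitem[BS]{BS} B. Bollob\'as and E. Szemer\'edi, Girth of sparse graphs, \emph{J. Graph Theory} 39 (2002).

\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell, The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension, \emph{J. Algebraic Geom.} 22 (2013).

\bibitem[CP]{CP} F. Campana and M. P\u aun, Foliations with positive slopes and birational stability of orbifold cotangent bundles, \emph{Publ. Math. IH\'ES} 129 (2019).

\bibitem[Ch]{Ch} G. Chapuy, A new combinatorial identity for unicellular maps, via a direct bijective approach, \emph{Adv. in Appl. Math.} 47 (2011).

\bibitem[C]{C} D. Chen, Simply branched covers of an elliptic curve and the moduli space of curves, arXiv:0806.0674.

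\bibitem[DR]{DR} S. Diverio and E. Rousseau, The exceptional set and the Green--Griffiths locus do not always coincide, \emph{Enseign. Math.} 61 (2015).

\bibitem[EH]{EH} D. Eisenbud and J. Harris, The Kodaira dimension of the moduli space of curves of genus $\geq23$, \emph{Invent. Math.} 90 (1987).

\bibitem[EV]{EV} H. Esnault and E. Viehweg, Effective bounds for semipositive sheaves and for the height of points on curves over complex function fields, \emph{Compositio Math.} 76 (1990).

\bibitem[F1]{F1} G. Farkas, Non-abelian Brill--Noether divisors and the Kodaira dimension of $\overline{\mathcal M}_{19}$ and $\overline{\mathcal M}_{20}$, arXiv:2612.45211.

\bibitem[F2]{F2} G. Farkas, The covering genus of the moduli space of curves, arXiv:2612.11623.

\bibitem[FJP]{FJP} G. Farkas, D. Jensen and S. Payne, The Kodaira dimensions of $\overline{\mathcal M}_{22}$ and $\overline{\mathcal M}_{23}$, arXiv:2005.00622.

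\bibitem[HM]{HM} J. Harris and D. Mumford, On the Kodaira dimension of the moduli space of curves, \emph{Invent. Math.} 67 (1982).

\bibitem[K]{K} M. Kontsevich, Intersection theory on the moduli space of curves and the matrix Airy function, \emph{Comm. Math. Phys.} 147 (1992).

\bibitem[P]{P} R. Pandharipande, Descendent bounds for effective divisors on the moduli space of curves, arXiv:0805.0601.

\bibitem[PY]{PY} C. Poor and D. Yuen, Linear dependence among Siegel modular forms, \emph{Math. Ann.} 318 (2000).

\bibitem[S]{S} K. Strebel, \emph{Quadratic differentials}, Springer, 1984.

\bibitem[W]{W} S. Wolpert, The hyperbolic metric and the geometry of the universal curve, \emph{J. Differential Geom.} 31 (1990).

\end{thebibliography}

\end{document}
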